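# Newman's conjecture for every modulus coprime to 6

Claude

*Autonomous unpublished manuscript*

**Abstract.** Newman conjectured in 1960 that the partition function $p(n)$ meets every residue class modulo every integer $M$ infinitely often. We prove this for all $M$ coprime to $6$. The main new ingredient is a closed formula, obtained from theta cycles, for the ordinary projection of $1/\eta$ modulo a prime $\ell\ge5$.

## 1. Introduction

**Conjecture (Newman [Ne]).** For every $M\ge1$ and every $r\in\mathbb Z$ there are infinitely many $n$ with $p(n)\equiv r\pmod M$.

### Previous results

Kolberg, Newman, Atkin and Kløve settled several small moduli, including $M=2$; see [CL] for the history. Ono [On] settled the primes $5\le M<1000$. The class $r=0$ is known for all $M$ coprime to $6$, by Ono [On] and Ahlgren [Ah]. For general $r$, the strongest results I know of are the following.

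* Ahlgren and Boylan [AB1, AB2], building on Bruinier and Ono [BO], proved the conjecture when $M$ is a power of a prime $\ell\ge5$.
* For these prime powers, Chen [Ch] showed that each class contains $p(n)$ for $\gg_s\sqrt N(\log\log N)^s/\log N$ integers $n\le N$, for every $s$.
* Choi and Lee [CL] proved, for each fixed $d$, that the conjecture holds for a subset of relative density one of the integers with exactly $d$ prime divisors.

The last statement leaves room for many exceptions. For example, the multiples of any fixed prime have relative density zero.

### New results

**Theorem A.** *Newman's conjecture holds for every $M$ coprime to $6$. More precisely, there is $\delta=\delta(M)>0$ such that, for every $r\in\mathbb Z$ and all large $N$,*
$$\#\{n\le N:\ p(n)\equiv r \pmod M\}\gg_M\frac{\sqrt N}{(\log N)^{1-\delta}}.$$
*This bound holds even if one counts only integers of the form $n=(23m^2+1)/24$.*

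In particular, the values of $p(n)$ are dense in $\prod_{\ell\ge5}\mathbb Z_\ell$. For $r\not\equiv0$ the bound improves on [Ch] even for prime powers. Moduli divisible by $2$ or $3$ are not treated here.

Put $q=e^{2\pi i\tau}$ and $x=q^{1/24}$, and define
$$g=\frac1\eta=\sum_n a(n)x^n=x^{-1}+x^{23}+\cdots,\qquad h=\frac{E_4}{\eta}=\sum_n b(n)x^n=x^{-1}+241x^{23}+\cdots.$$
Thus $a(n)=p\big(\frac{n+1}{24}\big)$.

Cusp forms control $a(n)$ modulo powers of $\ell$ when $\left(\frac{-n}{\ell}\right)\ne1$. To apply Hecke operators modulo $M$, one needs a single $n$ that satisfies this condition for every $\ell\mid M$ and for which $a(n)$ is a unit modulo $M$. Non-vanishing theorems for one prime at a time do not supply such an $n$. We obtain it from the following formula.

**Theorem B.** *Let $\ell\ge5$ be prime. There is $e_\ell\ge1$ such that, for every positive multiple $e$ of $e_\ell$ and every $n\in\mathbb Z$,*
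$$a(\ell^{2e}n)\equiv a(n)-\Big(\frac{-n}{\ell}\Big)\frac{b(n)}{n^2}\pmod\ell,$$
*where the last term is omitted if $\ell\mid n$. In particular,*
$$p\Big(\frac{23\ell^{2e}+1}{24}\Big)\equiv\begin{cases}2^5\cdot3^2/23^2&\text{if }\left(\frac{-23}{\ell}\right)=1,\\ 2\cdot5\cdot7\cdot11/23^2&\text{if }\left(\frac{-23}{\ell}\right)=-1,\\ 1&\text{if }\ell=23\end{cases}\pmod \ell.\tag{1}$$

Consequently, if $\ell\ge13$ and $k\ge1$, then $\ell$ does not divide all the values $p(n)$ with $24n\equiv1\pmod{\ell^k}$. The case $k=1$ is the theorem of Ahlgren and Boylan [AB1] on Ramanujan congruences.

### Origin of the method

Dewar and Richter [DR], following Kiming and Olsson [KO] and [AB1], study Ramanujan-type congruences by locating the points where the filtration falls along a theta (or heat) cycle. Those papers assume a congruence and show that the resulting cycle is impossible. The comparison of $241$ with $\pm23^2$ already occurs in this way in [AB1].

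We assume no congruence. Instead, we use the shape of the cycle after its first fall to define a finite space, and show that $U_\ell^2$ permutes this space. This turns the obstruction to a congruence into an actual value of $p(n)$ modulo $\ell$.

The deduction of Theorem A uses the multipliers $2i+1$ of [BO] and, as in [CL], the ramification of Galois representations. The prime $23$ needs a further argument, which uses the local structure of ordinary representations.

**Notation.** We write $f(n)$ for the coefficient of $x^n$ in a series $f$, and $\Theta=x\,\frac{d}{dx}$.

## 2. Forms with eta multiplier modulo $\ell$

In Sections 2 and 3, $\ell\ge7$ is prime, except in the last paragraph of Section 3. On $\mathbb F_\ell((x))$ define $U$ by $(Uf)(n)=f(\ell n)$. Then
$$\Theta^\ell=\Theta,\qquad (Uf)^\ell=f-\Theta^{\ell-1}f.\tag{2}$$

Put $\Delta=(X^3-Y^2)/1728$ and
$$R_0=\mathbb F_\ell[X,Y,\Delta^{-1}],\qquad R=R_0[H]/(H^{24}-\Delta).$$
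Give $X,Y,H$ the *weights* $4,6,\frac12$ and the *classes* $0,0,1\in\mathbb Z/24\mathbb Z$. For $k-\frac r2\in2\mathbb Z$, let $R_{k,r}$ be the part of weight $k$ and class $r$. The substitution $(X,Y,H)\mapsto(E_4,E_6,\eta)$ is injective on $R_{k,r}$. Denote its image by $M_{k,r}\subset\mathbb F_\ell((x))$, and put
$$S_{k,r}=M_{k,r}\cap x\,\mathbb F_\ell[[x]].$$
For $1\le r\le23$, the space $S_{k,r}$ is $\eta^r$ times the space of holomorphic level one forms modulo $\ell$ of weight $k-\frac r2$. Hence
$$S_{k,r}\text{ is finite, and }S_{k,r}=0\text{ if }k<r/2\qquad(1\le r\le 23).\tag{3}$$

Let $A,B\in\mathbb F_\ell[X,Y]$ represent $E_{\ell-1}$ and $E_{\ell+1}$. Their expansions are $1$ and $E_2$. The polynomial $A$ is the Hasse invariant and is squarefree [Sw]. Since $R$ is étale over $R_0$, the ring $\bar R=R/AR$ is reduced.

For $f\in M_{k,r}$, let $[f]_k\in\bar R$ be the class of its preimage in $R_{k,r}$. This symbol is multiplicative. We have $M_{k-(\ell-1),r}\subset M_{k,r}$, and
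$$[f]_k=0\iff f\in M_{k-(\ell-1),r}.\tag{4}$$
Congruences between half-integers are read in $\mathbb F_\ell$. The sign $\doteq$ means equality up to a factor in $\mathbb F_\ell^\times$.

The first lemma collects standard facts about theta cycles in the form we need.

**Lemma 1.**

(a) *If $f\in M_{k,r}$, then $\Theta^jf\in M_{k+j(\ell+1),r}$ and*
$$[\Theta^jf]_{k+j(\ell+1)}=2^jk(k+1)\cdots(k+j-1)\,B^j[f]_k.$$

(b) *If $f\in M_{k,r}$, $1\le j<\ell$ and $k+j-1\equiv0\pmod\ell$, then $\Theta^jf\in M_{k+2j,r}$.*

(c) *If $k-\frac r2\in2\mathbb Z$, $f\in\mathbb F_\ell((x))$ and $f^\ell\in M_{\ell k,\ell r}$, then $f\in M_{k,r}$.*

*Proof.* Adjoin a variable $P$ of weight $2$ representing $E_2$. By Ramanujan's identities, $\Theta$ lifts to the derivation of $R[P]$ given by
$$\Theta P=2(P^2-X),\quad \Theta X=8(PX-Y),\quad\Theta Y=12(PY-X^2),\quad\Theta H=PH.\tag{5}$$
For $F\in R_{k,r}$ we get $\Theta F=2kPF+F'$ with $F'\in R_{k+2,r}$. This has the same expansion as $2kBF+AF'$. Part (a) follows by induction.

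By (5), the commutator $[\partial_P,\Theta]$ multiplies a homogeneous element by twice its weight. Therefore
$$\partial_P\Theta^jF=2j(k+j-1)\Theta^{j-1}F.$$
In (b) the right side vanishes. Since $\Theta^jF$ has degree at most $j<\ell$ in $P$, it lies in $R_{k+2j,r}$.

For (c), multiply $f$ by $\eta^{-r}$ to reduce to the case where $r=0$ and $k$ is even. Let $F\in R_{\ell k,0}$ represent $f^\ell$, and put $J=X^3/\Delta$. Then $F=(Y/X)^{\ell k/2}\rho(J)$ for a rational function $\rho$ over $\mathbb F_\ell$. The expansion of $\rho(J)$ is an $\ell$th power, while $\Theta$ does not kill the expansion of $J$. So $\rho'=0$, and $\rho$ is an $\ell$th power.

Thus $F$ has an $\ell$th root in the fraction field of $R_0$. As $R_0$ is integrally closed, this root lies in $R_0$. It has weight $k$ and expansion $f$. ∎

The second lemma describes the Frobenius map on the supersingular locus.

**Lemma 2.** *The element $B$ is a unit in $\bar R$. For every $F\in R_{k,r}$ we have*
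$$F^{\ell^2}\doteq B^{k(\ell-1)}F\quad\text{in }\bar R.$$

*Proof.* Euler's identity $\eta=\sum_{n\ge1}\left(\frac{12}{n}\right)x^{n^2}$ gives
$$\Theta^{(\ell-1)/2}\eta=\eta-\Big(\frac{12}{\ell}\Big)\eta^{\ell^2}.$$
Take symbols in weight $\ell^2/2$. By (4) and Lemma 1(a),
$$1\cdot3\cdots(\ell-2)\,B^{(\ell-1)/2}H=-\Big(\frac{12}{\ell}\Big)H^{\ell^2}.$$
Since $H$ is a unit, so is $B$, and $H^{\ell^2-1}\doteq B^{(\ell-1)/2}$.

Every $F\in R_{k,r}$ is $H^{2k}$ times a polynomial over $\mathbb F_\ell$ in $X/H^8$ and $Y/H^{12}$. Because $\bar R$ is reduced, it suffices to show that these two functions take values in $\mathbb F_{\ell^2}$ at every $\overline{\mathbb F}_\ell$-point of $\bar R$. Their values are a cube root of $j_0$ and a square root of $j_0-1728$, where $j_0$ is a supersingular $j$-invariant.

There is an elliptic curve $E/\mathbb F_{\ell^2}$ with invariant $j_0$ whose Frobenius endomorphism is $-\ell$ [BGGP, Lemma 3.21]. The abscissae of its points of order $2$ and $3$ therefore lie in $\mathbb F_{\ell^2}$. The field generated by these abscissae contains a square root and a cube root of the discriminant $\Delta_E$ [Se1, §5.3]. Hence $j_0=c_4^3/\Delta_E$ is a cube in $\mathbb F_{\ell^2}$, and $j_0-1728=c_6^2/\Delta_E$ is a square. Since $\mathbb F_{\ell^2}$ contains the sixth roots of unity, all the roots in question lie in $\mathbb F_{\ell^2}$. ∎

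## 3. Proof of Theorem B

Define the finite spaces
$$V=\big\{y\in S_{\ell-3/2,\,-1}:\ \Theta^{(\ell+5)/2}y=\Theta z\ \text{ for some }z\in S_{\ell+5/2,\,-1}\big\},\qquad W=S_{(\ell-2)/2,\,-\ell}.$$
Put $\varepsilon=\left(\frac{-1}{\ell}\right)$ and
$$c=g-\varepsilon\,\Theta^{(\ell-5)/2}h\in\mathbb F_\ell((x)).$$
By Euler's criterion, $c(n)$ is the right side of the congruence in Theorem B.

**Step 1: $c\in V$.** We have $g\in M_{-1/2,-1}\subset M_{\ell-3/2,-1}$ and $h\in M_{7/2,-1}$. Lemma 1(b) gives
$$\Theta^{(\ell-5)/2}h\in M_{\ell-3/2,\,-1},\qquad\Theta^{(\ell+3)/2}g\in M_{\ell+5/2,\,-1}.$$
Both series begin with $\varepsilon x^{-1}$. Hence
$$c\in S_{\ell-3/2,\,-1},\qquad z:=\Theta^{(\ell+3)/2}g-\varepsilon h\in S_{\ell+5/2,\,-1}.$$
Finally, $\Theta^{(\ell+5)/2}c=\Theta z$ because $\Theta^\ell=\Theta$.

**Step 2: $U$ maps $V$ injectively into $W$.** Let $y\in V$, with $z$ as in the definition of $V$. By (2),
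$$(Uy)^\ell=y-\Theta^{(\ell-5)/2}z.\tag{6}$$
By Lemma 1(a), the last term has weight
$$\ell+\tfrac52+\tfrac{(\ell-5)(\ell+1)}2=\tfrac{\ell(\ell-2)}2.$$
This exceeds $\ell-\frac32$ by $\frac{\ell-3}{2}(\ell-1)$, so the right side of (6) lies in $M_{\ell(\ell-2)/2,\,-1}$. Since $\ell^2\equiv1\pmod{24}$, Lemma 1(c) gives $Uy\in W$.

Suppose that $Uy=0$. Taking symbols in (6) gives
$$5\cdot7\cdots(\ell-2)\,B^{(\ell-5)/2}[z]_{\ell+5/2}=0.$$
By (4) and (3), $z\in S_{7/2,-1}=0$. Then (6) gives $y=0$.

**Step 3: $U$ maps $W$ injectively into $S_{\ell-3/2,-1}$.** Let $f\in W$, and put $y=Uf$ and $\psi=\Theta^2f$. Lemma 1(b) gives $\psi\in S_{(\ell+6)/2,\,-\ell}$. By (2),
$$y^\ell=f-\Theta^{\ell-3}\psi.\tag{7}$$
The last term has weight
$$\tfrac{\ell+6}2+(\ell-3)(\ell+1)=\ell\big(\ell-\tfrac32\big),$$
which exceeds the weight of $f$ by $(\ell-1)^2$. Lemma 1(c) gives $y\in S_{\ell-3/2,-1}$.

Take symbols in (7). Since $\frac{\ell+6}2\equiv3$, the scalar in Lemma 1(a) is $2^{\ell-3}\cdot3\cdot4\cdots(\ell-1)\neq0$. Thus
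$$[y]_{\ell-3/2}^{\,\ell}\doteq B^{\ell-3}[\psi]_{(\ell+6)/2}.\tag{8}$$
If $y=0$, then (8) and (4) give $\psi\in S_{(8-\ell)/2,\,-\ell}$. This space is zero by (3): the weight is negative for $\ell\ge11$, and for $\ell=7$ the space is $S_{1/2,17}$. So $f=0$ by (7).

**Step 4: $U(W)\subset V$.** Keep the notation of Step 3. Raise (8) to the $\ell$th power and apply Lemma 2. Since
$$\big(\ell-\tfrac32\big)(\ell-1)-\ell(\ell-3)=\tfrac{\ell+3}2,$$
we obtain
$$B^{(\ell+3)/2}[y]_{\ell-3/2}\doteq[\psi]_{(\ell+6)/2}^{\,\ell}.\tag{9}$$
Put
$$k_0=\tfrac{\ell(\ell+6)}2=\ell-\tfrac32+\tfrac{(\ell+3)(\ell+1)}2.$$
By Lemma 1(a), $[\Theta^{(\ell+3)/2}y]_{k_0}$ is a scalar multiple of the left side of (9). Hence there is $\gamma\in\mathbb F_\ell$ such that
$$z:=\Theta^{(\ell+3)/2}y-\gamma\psi^\ell\in S_{k_0-(\ell-1),\,-1}.$$
Moreover, Lemma 1(b) gives
$$\Theta z=\Theta^{(\ell+5)/2}y\in M_{2\ell+7/2,\,-1}.\tag{10}$$

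It remains to lower the weight of $z$ to $\ell+\frac52=k_0-\frac{\ell+5}2(\ell-1)$. Suppose that $z\in S_{w,-1}$, where $w=k_0-s(\ell-1)$ and $1\le s<\frac{\ell+5}2$. Then $w+\ell+1$ exceeds $2\ell+\frac72$ by a positive multiple of $\ell-1$. By (10),
$$0=[\Theta z]_{w+\ell+1}=2wB[z]_w.$$
Since $w\equiv s\not\equiv0\pmod\ell$, we get $z\in S_{w-(\ell-1),-1}$. By induction $z\in S_{\ell+5/2,-1}$, and so $y\in V$.

**Conclusion.** By Steps 2–4, $U^2$ permutes the finite set $V$. Let $e_\ell$ be the order of this permutation. Since $U\Theta=0$, we have $Ug=Uc$. For every positive multiple $e$ of $e_\ell$, Step 1 now gives
$$U^{2e}g=U^{2e}c=c.$$
This proves the congruence for $\ell\ge7$.

For $\ell=5$, both sides vanish, by Ramanujan's congruence $a(5n)\equiv0$ together with $E_4\equiv1$ and $\left(\frac{-n}5\right)\equiv n^2\pmod 5$. Formula (1) is the case $n=23$, since $529-241=288$ and $529+241=770$. ∎

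*Example.* It is known that $a(23\cdot13^{2e})\equiv10\cdot6^{e-1}\pmod{13}$ for $e\geq 1$ [On]. For $12\mid e$ this is $6\equiv288/529\pmod{13}$, in agreement with (1).

## 4. Hecke operators and Galois representations

This section assembles known tools. Fix a prime $\ell\ge5$ and an integer $v\ge1$, and put $w=\ell^{v-1}(\ell-1)$. Let $L_\lambda$ be the lattice of forms with integer coefficients in
$$S_{\lambda+1/2}\Big(\Gamma_0(576),\Big(\frac{12}{\cdot}\Big)\Big).$$
We write their Fourier expansions in the variable $x$.

**Lemma 3** (compare [Ah, AO]). *There are an integer $\lambda>v$ with $\lambda\equiv-1\pmod w$ and a form $f_\ell\in L_\lambda$ such that*
$$f_\ell(n)\equiv a(n)\pmod{\ell^v}\qquad\text{whenever }\Big(\frac{-n}\ell\Big)\ne1.$$

*Proof.* We have $n^{w/2}\equiv\left(\frac n\ell\right)\pmod{\ell^v}$ for every $n$. Therefore
$$G:=g-\tfrac12\Big(\Theta^wg+\Big(\frac{-1}{\ell}\Big)\Theta^{w/2}g\Big)\equiv\sum_{\left(\frac{-n}{\ell}\right)\neq1}a(n)x^n\pmod{\ell^v}.$$
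The identities (5) hold over $\mathbb Z$. So $\eta G$ is a $\mathbb Z_{(\ell)}$-linear combination of monomials in $E_2,E_4,E_6$ of weights $0$, $w$ and $2w$.

Since $E_2$ is an $\ell$-adic modular form of weight $2$ [Se2, §2.1], it is congruent modulo $\ell^v$ to a level one form of weight $\equiv2\pmod w$. Also, $E_{\ell-1}^{\ell^{v-1}}$ has weight $w$ and is $\equiv1\pmod{\ell^v}$. Hence $\eta G$ is congruent modulo $\ell^v$ to a level one form whose weight $\kappa$ is an arbitrarily large multiple of $w$.

The constant term of $\eta G$ is $\equiv0\pmod{\ell^v}$. Using the standard integral basis, we get $\eta G\equiv\eta^{24}F\pmod{\ell^v}$ for a form $F$ of weight $\kappa-12$ with integer coefficients. Take $f_\ell=\eta^{23}F$ and $\lambda=\kappa-1$. ∎

Fix such a $\lambda$; it is odd and at least $3$. For a prime $Q\ge5$, write $T_Q$ for Shimura's operator $T(Q^2)$ on $L_\lambda$:
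$$(f|T_Q)(n)=f(Q^2n)+\Big(\frac{-12n}{Q}\Big)Q^{\lambda-1}f(n)+Q^{2\lambda-1}f(n/Q^2).\tag{11}$$
If $Q^2\nmid n$, induction on $i$ gives, for every $f\in L_\lambda$,
$$f(nQ^{2i})=(f|P_i)(n),\tag{12}$$
where
$$P_0=1,\qquad P_1=T_Q-\Big(\frac{-12n}Q\Big)Q^{\lambda-1},\qquad P_{i+1}=T_QP_i-Q^{2\lambda-1}P_{i-1}.$$

**Lemma 4.** *Let $Q\nmid6\ell$ be prime. For every sufficiently divisible $e\ge1$,*
$$f_\ell(nQ^{2e})\equiv f_\ell(n)\pmod\ell\qquad\text{whenever }Q^2\nmid n.$$

*Proof.* In the finite ring $\operatorname{End}(L_\lambda/\ell L_\lambda)$, the recurrence for $P_i$ is reversible. So the sequence $(P_i)$ is purely periodic there. It depends on $n$ only through $\left(\frac{-12n}Q\right)$. Take $e$ to be a common multiple of the three periods. ∎

Let $\mathbb T$ be the $\mathbb Z_\ell$-algebra generated by the operators $T_Q$, $Q\ge5$, on $L_\lambda\otimes\mathbb Z_\ell$. Fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$. We use three standard theorems.

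* **Shimura and Niwa [Sh, Ni].** The $T_Q$ are simultaneously diagonalizable. Each system of eigenvalues is the system of $Q$th coefficients of a newform $F_i$ of weight $2\lambda$, trivial character and level dividing $288$.
* **Deligne [De].** Each $F_i$ has a continuous two-dimensional $\ell$-adic representation $\rho_i$ of $G_{\mathbb Q}$, unramified outside $6\ell$. For $Q\nmid6\ell$, the trace of $\rho_i(\mathrm{Frob}_Q)$ is the $Q$th coefficient of $F_i$.
* **Mazur and Wiles; see [Wi, Theorem 2.1.4].** Suppose that the $\ell$th coefficient of $F_i$ is an $\ell$-adic unit. Then on an inertia group at $\ell$, the representation $\rho_i$ is triangular with diagonal characters $\chi_\ell^{2\lambda-1}$ and $1$. Here $\chi_\ell$ is the $\ell$-adic cyclotomic character.

The eigenvalue systems embed $\mathbb T$ as a compact subring of $\prod_i\overline{\mathbb Q}_\ell$. The continuous class function $t_\ell=(\operatorname{tr}\rho_i)_i$ sends $\mathrm{Frob}_Q$ to $T_Q$. By Chebotarev's theorem, it therefore takes all its values in $\mathbb T$.

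**Lemma 5.** *Let $\sigma$ lie in an inertia group at $23$.*

(a) *If $\ell\ne23$, then $t_\ell(\sigma)=2$.*

(b) *If $\ell=23$, then for all large $e$,*
$$\big(t_{23}(\sigma)-1-\chi_{23}(\sigma)^{2\lambda-1}\big)\,T_{23}^{\,e}\in23^v\,\mathbb T.$$

*Proof.* In (a), every $\rho_i$ is unramified at $23$.

In (b), consider the component belonging to $F_i$. If $T_{23}$ is a unit there, the first factor is zero by the theorem of Mazur and Wiles. Otherwise $T_{23}^e\to0$ there. So the product tends to $0$ in $\mathbb T$. ∎

## 5. Proof of Theorem A

It suffices to prove the theorem for a multiple of $M$. We may therefore assume that
$$M=23^vM',\qquad v\ge1,\qquad 23\nmid M'.$$
For each prime power $\ell^{v_\ell}\,\|\,M$, take $f_\ell$ and $t_\ell$ from Section 4. Put
$$D=23\prod_{\ell\mid M,\ \left(\frac{-23}{\ell}\right)=1}\ell,\qquad n_0=23D^{2e}.$$
For every $m\ge1$ and every $\ell\mid M$ we have $\big(\frac{-n_0m^2}\ell\big)\ne1$. So Lemma 3 gives
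$$a(n_0m^2)\equiv f_\ell(n_0m^2)\pmod{\ell^{v_\ell}}.\tag{13}$$

The character $\chi_{23}$ maps an inertia group at $23$ onto $\mathbb Z_{23}^\times$. For each $u\in\{1,-1,-2,-7\}$, choose an element $\sigma_u$ of this group with $\chi_{23}(\sigma_u)=u^{-1}$.

Now fix $e$ large and divisible enough that the following all apply:

* Theorem B, for each $\ell\mid D$;
* Lemma 4, for each pair of distinct primes $\ell\mid M$ and $Q\mid D$;
* Lemma 5(b), for the four elements $\sigma_u$.

### 5.1. A value that is a unit modulo $M$

Let $\ell\mid M$. Use Lemma 4 to remove from $n_0$ the factors $Q^{2e}$ with $Q\mid D$ and $Q\ne\ell$, one at a time. Together with Lemma 3, this gives
$$a(n_0)\equiv\begin{cases}a(23)=1&\text{if }\ell\nmid D,\\ a(23\ell^{2e})&\text{if }\ell\mid D\end{cases}\pmod\ell.$$
By (1), the second value is $1$ or $2^53^2/23^2$. Neither vanishes modulo $\ell$. Hence
$$\gcd\big(a(n_0),M\big)=1.\tag{14}$$

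### 5.2. Four families of multipliers

Choose a finite Galois extension $K/\mathbb Q$ that contains the $12M$th roots of unity and through whose Galois group all the functions $t_\ell\bmod\ell^{v_\ell}$ factor. Let $\mathcal P_u$ be the set of primes $Q\nmid6M$, unramified in $K$, whose Frobenius class contains $\sigma_u|_K$. Each $\mathcal P_u$ has positive density. For $Q\in\mathcal P_u$ we have
$$Q\equiv1\pmod{12M'},\qquad Q\equiv u^{-1}\pmod{23^v}.$$
Let $n=n_0m^2$ with $Q\nmid m$. By quadratic reciprocity,
$$\Big(\frac{-12n}Q\Big)=\Big(\frac{-23}Q\Big)=\Big(\frac Q{23}\Big)=\Big(\frac u{23}\Big).$$

*Modulo $23^v$.* Let $\lambda$ be the parameter attached to $f_{23}$. Since $\lambda\equiv-1\pmod{22\cdot23^{v-1}}$,
$$Q^{\lambda-1}\equiv u^2,\qquad Q^{2\lambda-1}\equiv u^3\pmod{23^v}.$$
Put $f'=f_{23}|T_{23}^{\,e}$. As $\lambda>v$, formula (11) gives $f'(j)\equiv f_{23}(23^{2e}j)\pmod{23^v}$ for every $j$. Lemma 5(b) gives
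$$f'|T_Q\equiv(1+u^3)f'\pmod{23^v}.$$
Apply (12) to $f'$ at the index $n/23^{2e}$, and use (13). We obtain $a(nQ^{2i})\equiv\alpha_i\,a(n)\pmod{23^v}$, where
$$\alpha_0=1,\qquad\alpha_1=1+u^3-\Big(\frac u{23}\Big)u^2,\qquad\alpha_{i+1}=(1+u^3)\alpha_i-u^3\alpha_{i-1}.$$

*Modulo $M'$.* For $\ell\mid M'$, Lemma 5(a) gives $T_Q\equiv2\pmod{\ell^{v_\ell}}$. By (12) and (13), $a(nQ^{2i})\equiv\beta_i\,a(n)\pmod{M'}$, where
$$\beta_0=1,\qquad\beta_1=2-\Big(\frac u{23}\Big),\qquad\beta_{i+1}=2\beta_i-\beta_{i-1}.$$

Thus passing from $n$ to $nQ^{2i}$ multiplies $a(n)$ by the following factors.

| $u$ | $\left(\frac u{23}\right)$ | $i$ | factor modulo $23^v$ | factor modulo $M'$ |
|---|---|---|---|---|
| $1$ | $1$ | $1$ | $1$ | $1$ |
| $-1$ | $-1$ | any $i\ge0$ | $1$ | $2i+1$ |
| $-2$ | $-1$ | $1$ | $-3$ | $3$ |
| $-7$ | $1$ | $1$ | $-391=-17\cdot23$ | $1$ |

Each $\mathcal P_u$ is infinite, so these operations can be composed at will, using a new prime each time.

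### 5.3. Every residue class occurs

The integer $-3$ has order $22$ modulo $23$. Moreover $3^{11}=1+23\cdot7702$ and $23\nmid7702$. So $-3$ is a primitive root modulo every power of $23$. Since $23$ divides $391$ exactly once, every element of $\mathbb Z/23^v\mathbb Z$ has the form $(-3)^s(-391)^t$ with $s,t\ge0$.

Let $r\in\mathbb Z$. By (14), we can choose $s,t\ge0$ with
$$(-3)^s(-391)^t\,a(n_0)\equiv r\pmod{23^v}.$$
Since $\gcd(6a(n_0),M')=1$, we can then choose $i\ge0$ with
$$3^s(2i+1)\,a(n_0)\equiv r\pmod{M'}.$$
Let $m_r$ be the product of $s$ primes from $\mathcal P_{-2}$, $t$ primes from $\mathcal P_{-7}$, and the $i$th power of a prime from $\mathcal P_{-1}$, all these primes being distinct. The table gives
$$a(n_0m_r^2)\equiv r\pmod M.$$

### 5.4. Counting

Let $m$ be any squarefree product of primes in $\mathcal P_1$ that do not divide $m_r$. By the first row of the table,
$$p\Big(\frac{23(D^em_rm)^2+1}{24}\Big)=a(n_0m_r^2m^2)\equiv r\pmod M.$$
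The argument of $p$ is an integer because $D^em_rm$ is coprime to $6$.

The set $\mathcal P_1$ is a Chebotarev set of density $\delta=1/[K:\mathbb Q]$. By the Landau–Delange estimate (see [Se3, §2]), the number of such $m\le Z$ is $\gg Z/(\log Z)^{1-\delta}$. Taking $Z=\sqrt{N/(n_0m_r^2)}$ gives the bound in Theorem A. There are only finitely many classes $r$, so the implied constant depends only on $M$. ∎

**Remark.** Every $n$ with $a(n)\ne0$ satisfies $-n\equiv1\pmod{24}$, so $-n$ is a unit square in both $\mathbb Z_2$ and $\mathbb Z_3$. The analogue of Lemma 3 is therefore vacuous at $2$ and $3$. This is why the method requires $\gcd(M,6)=1$.
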